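\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title[Ricci flow with rotational symmetry]{Singularities of the Ricci flow with rotational symmetry and no K\"ahler condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Ricci flow on $\PP(\OO\oplus\OO(-k))\to\CC\PP^{n-1}$ is of Type I for all $U(n)$-invariant Riemannian initial metrics if and only if $k<n$. In this range, which includes $\CC\PP^n$ blown up at one point, we determine the parabolic blow-up limit at every point. Exactly five non-flat limits occur: three K\"ahler-Ricci solitons, a round cylinder and the Einstein metric of Page and B\'erard-Bergery. The same results hold over any Fano K\"ahler-Einstein base.
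\end{abstract}

\maketitle

\section{\bf Introduction}

For $n\geq 2$ and $k\geq 1$, let
$$X_{n,k}=\PP(\OO_{\CC\PP^{n-1}}\oplus\OO_{\CC\PP^{n-1}}(-k)).$$
The group $U(n)$ acts on $X_{n,k}$ with principal orbits $S^{2n-1}/\mathbb{Z}_k$ and two singular orbits, the sections $D_0$ and $D_\infty$. The manifold $X_{n,1}$ is the one-point blow-up of $\CC\PP^n$, and $X_{n,k}$ is Fano exactly when $k<n$. We consider the maximal solution of
\begin{equation}\label{rf}
\frac{\partial g}{\partial t}=-2Ric(g),\qquad g(0)=g_0,\qquad t\in[0,T),
\end{equation}
for a $U(n)$-invariant metric $g_0$. A finite time singularity is of Type I if $(T-t)|Rm|$ is bounded, and of Type II otherwise. A point is regular if the curvature stays bounded in a neighborhood of it, and singular otherwise.

When $g_0$ is K\"ahler, the flow contracts $D_0$, collapses the fibers or shrinks to a point \cite{SW}. Song \cite{So} proved that the first case is of Type I. Together with the work of Fong \cite{Fo} and Zhu \cite{Zhu}, this gave the Type I bound for every $k$, with a trichotomy of blow-up limits governed by the volume. The limit along $D_0$ was identified with the Feldman-Ilmanen-Knopf (FIK) soliton \cite{FIK} in \cite{Ma, GS}. More general K\"ahler flows with symmetry are treated in \cite{JST, FT1, FT2}. Without symmetry, the Type I bound holds on K\"ahler surfaces \cite{CHM, CCHZ, XZ2}, and Type I K\"ahler blow-downs to a smooth point are modeled on the FIK soliton \cite{XZ1}.

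If $g_0$ is not K\"ahler, no cohomology class controls the flow. For $n=2$, Isenberg, Knopf and \v{S}e\v{s}um \cite{IKS} studied a class of non-K\"ahler Type I solutions on $X_{2,1}$ and conjectured that they are modeled on the FIK soliton. Appleton \cite{Ap} found Type II solutions on the noncompact manifolds $\OO_{\CC\PP^1}(-k)$ for $k\geq 2$.

Our main result removes the K\"ahler hypothesis from the theorem of \cite{So}, for every $k$ for which this is possible, and identifies all the limits.

\begin{theorem}\label{main}
Let $1\leq k<n$ and let $g_0$ be any $U(n)$-invariant Riemannian metric on $X=X_{n,k}$. Then $T<\infty$ and the singularity is of Type I.

For $K_j\to\infty$, put $g_j(t')=K_jg(T+K_j^{-1}t')$. Exactly one of the following holds, where the whole sequence converges in the Cheeger-Gromov-Hamilton sense.
\begin{enumerate}
\item $Vol(g(t))$ is bounded away from zero. Then $(X,g_j,p)$ converges to the FIK soliton on $\OO_{\CC\PP^{n-1}}(-k)$ if $p$ is a singular point of $D_0\cup D_\infty$, to the round shrinking cylinder $\RR\times S^{2n-1}/\mathbb{Z}_k$ if $p$ is any other singular point, and to flat $\CC^n$ if $p$ is regular.
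\item $Vol(g(t))$ is comparable to $T-t$. Then $(X,g_j,p_j)$ converges to the standard shrinking $\CC^{n-1}\times\CC\PP^1$ for any points $p_j$.
\item $Vol(g(t))$ is comparable to $(T-t)^n$. Then $(X,g_j)$ converges either to the Koiso-Cao soliton \cite{Koi, Cao} or to the shrinking Einstein metric of Page and B\'erard-Bergery \cite{Pa, BB}.
\end{enumerate}
Each of the five non-flat limits occurs for every such $n$ and $k$.
\end{theorem}

The range of $k$ is optimal, in contrast with the K\"ahler case.

\begin{theorem}\label{main2}
Let $k\geq n$ and let $g_0$ be a $U(n)$-invariant Riemannian metric on $X_{n,k}$. Then $T<\infty$, and the singularity is of Type II if and only if the volume of $D_0$ or of $D_\infty$ tends to zero. This happens for some $g_0$. Otherwise, case (1) or case (2) of Theorem \ref{main} holds, and in case (1) both sections are regular.
\end{theorem}

Thus all invariant Ricci flows on $X_{n,k}$ are of Type I if and only if $X_{n,k}$ is Fano. We do not identify the limits at the scale of maximal curvature in the Type II case. Both theorems hold with $\CC\PP^{n-1}$ replaced by any Fano K\"ahler-Einstein manifold (Theorem \ref{general}).

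There are two main ingredients. The first is a monotonicity formula (Proposition \ref{mono}) which replaces the evolution of the K\"ahler class. It says that the area of a curve in $D_0$, corrected by a one-sided $L^1$ measure of the failure of the K\"ahler condition, decreases at least at the K\"ahler rate. The second is a rigidity theorem for shrinking solitons (Theorem \ref{rigid}), which shows that the correction is negligible at the parabolic scale. It is applied before the Type I bound is known, so it has to allow conical ends. Smooth solitons of this form were studied numerically in \cite{DHW, Do}; for their classification in real dimension four, see \cite{4a, 4b}.

Section 2 describes the ansatz and section 3 classifies the solitons. Section 4 contains the curvature estimates. We prove the Type I bound in section 5, identify the blow-up limits in section 6, and construct the examples in section 7.

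\section{\bf Rotational symmetry}

Put $m=n-1$. Let $(N,g_N)$ be a compact K\"ahler manifold of complex dimension $m$ with $Ric(g_N)=2ng_N$. Let $\mathcal{L}$ be a line bundle with $c_1(\mathcal{L})=\frac knc_1(N)$ for a rational number $k>0$. The Kobayashi-Ochiai bound on the Fano index \cite{KO} gives $k\geq1$. Let $X=\PP(\OO\oplus\mathcal{L}^{-1})$. The complement of its two sections $D_0,D_\infty$ is $(0,1)\times\Sigma$, where $\Sigma\to N$ is a circle bundle. It has a connection form $\eta$ with $d\eta=2\omega_N$ and period $2\pi/k$. We consider the metrics
\begin{equation}\label{ansatz}
g=ds^2+a^2\eta^2+b^2g_N,
\end{equation}
where $a$, $b$ and the distance $s$ from $D_0$ are radial, that is, functions of $x\in[0,1]$. Smoothness means that at each end $a$ is odd with $|a_s|=k$, and $b$ is even and positive. The Ricci flow preserves this form (see \cite{FT1}). Every $U(n)$-invariant metric on $X_{n,k}$ takes this form after an equivariant diffeomorphism. We prove our results in the following generality.

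\begin{theorem}\label{general}
Theorems \ref{main} and \ref{main2} hold for all initial metrics \eqref{ansatz} on $X$. The cylinder is now $\RR\times\Sigma$ with the Sasaki-Einstein metric on $\Sigma$, and the FIK, Koiso-Cao and Einstein metrics are their counterparts over $N$ \cite{DW, Koi, BB}.
\end{theorem}

We write $d$ for the distance to $D_0\cup D_\infty$, and
$$q=\frac{a^2}{b^2},\qquad y=\frac{bb_s}{a}.$$
The metric is K\"ahler if $y\equiv1$. The reversal $x\mapsto1-x$ preserves the ansatz and changes the sign of $y$, so the metric is also K\"ahler if $y\equiv-1$. The eigenvalues of the Ricci tensor in the radial, circle and horizontal directions are
\begin{align*}
R_0&=-\frac{a_{ss}}a-2m\frac{b_{ss}}b,\qquad
R_1=-\frac{a_{ss}}a-2m\frac{a_sb_s}{ab}+\frac{2mq}{b^2},\\
R_2&=-\frac{b_{ss}}b-\frac{a_sb_s}{ab}-(2m-1)\frac{b_s^2}{b^2}+\frac{2n-2q}{b^2}.
\end{align*}
The functions $-a_{ss}/a$, $-b_{ss}/b$ and $q/b^2-a_sb_s/(ab)$ are sectional curvatures of planes that are parallel along radial geodesics. The fibers of $X\to N$ are totally geodesic and mutually isometric. The projection $\Pi$ to their tangent spaces and the horizontal sectional curvatures satisfy
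\begin{equation}\label{oneill}
|\nabla\Pi|^2+|\sec_{\rm hor}|\leq C(1+q+b_s^2)\,b^{-2}.
\end{equation}

\section{\bf Shrinking solitons}

In this section $g$ is a metric \eqref{ansatz} over an open interval of $s$, and $f$ is a radial function with $Ric+\nabla^2f=\lambda g$, $\lambda>0$. Primes denote $d/ds$. We call the soliton \emph{admissible} if each end of the interval is of one of the following kinds.
\begin{itemize}
\item A \emph{bolt}: a finite end at which $a$ is odd with $|a'|=k$, the functions $b$ and $f$ are even, and $b>0$.
\item A \emph{tip}: a finite end near which, with $\delta$ the distance to the end, $a$ and $b$ are comparable to $\delta$, $|a'|+|b'|\leq C$, $|Rm|\leq C\delta^{-2}$ and $f\geq-C$.
\item An \emph{infinite end}, on which the scalar curvature $R$ is nonnegative.
\end{itemize}

\begin{theorem}\label{rigid}
An admissible soliton is the cylinder, or has constant $f$, or has $y\equiv\pm1$. In all cases $|y|\leq1$.
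\end{theorem}

Put $w=ab^{2m}e^{-f}$, $\xi=w'/w$ and $\ell^2=(a'/a)^2+2m(b'/b)^2$. The soliton equations are
\begin{equation}\label{sol}
\begin{gathered}
\xi'=-\lambda-\ell^2,\qquad
\Big(\frac{wa'}a\Big)'=w\Big(\frac{2mq}{b^2}-\lambda\Big),\\
\Big(\frac{wb'}b\Big)'=w\Big(\frac{2n-2q}{b^2}-\lambda\Big).
\end{gathered}
\end{equation}
As on any soliton, $R+f'^2-2\lambda f$ and $f''+\xi f'+2\lambda f$ are constant. Let $\mathcal{D}v=v''+\xi v'+\lambda v$. Differentiating the second constant and using \eqref{sol}, we find
\begin{equation}\label{lin}
\mathcal{D}f'=\ell^2f',\qquad
\mathcal{D}a=\Big(\ell^2-\frac{2mq(y^2-1)}{b^2}\Big)a.
\end{equation}

\begin{lemma}\label{ends}
Each end is approached by a sequence along which
$$wq'/q,\qquad w(af''-a'f'),\qquad (1+|s|)\,w\,(|f'|+|f''|)$$
tend to zero. At an infinite end, $f\to\infty$.
\end{lemma}

\begin{proof}
This is clear at a bolt. At a tip it follows from $w=O(\delta^{2m+1})$, $f''=O(\delta^{-2})$ and $f'=O(\delta^{-1})$.

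Suppose $s\to\infty$. Since $R\geq0$, we have $|f'|\leq Cs$. Let $I$ be a primitive of $\ell^2$. The first equation of \eqref{sol} gives $I\leq Cs+C\sqrt{I'}$. If $I\geq2Cs$ at some large $s$, then this inequality persists and $I'\geq I^2/(4C^2)$, so $I$ blows up at a finite $s$. Hence $I\leq2Cs$ for large $s$. It follows that $\ell$ is bounded along a sequence, that $|\xi|+|\log a|+|\log b|=O(s)$, and that $f''=O(s^2)$. Since $\log w\leq-\lambda s^2/2+Cs$, the lemma follows.
\end{proof}

\begin{lemma}\label{monof}
If $f$ is not constant and $f'$ has an interior zero, then the soliton is the cylinder.
\end{lemma}

\begin{proof}
We may assume $f'(0)=0$ and, after reversing $s$, that $\xi(0)\leq0$. Then $\xi+\lambda s\leq0$ for $s\geq0$. Choose $v=\pm f'$ with $v'(0)>0$, and put $W=w(sv'-v)$. By \eqref{lin},
$$W'=wv\,(s\ell^2-\xi-\lambda s).$$
As long as $v>0$, the function $W$ is nondecreasing and nonnegative, and therefore $v/s$ is nondecreasing. So this holds up to the right end. Lemma \ref{ends} forces $W\equiv0$, and hence $\ell\equiv0$, for $s>0$. By analyticity $a$ and $b$ are constant, and \eqref{sol} gives $a=b$.
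\end{proof}

We now use the variable $r$ with $dr=ab^{-2}ds$, and write dots for $d/dr$. At a bolt $r$ is finite and $|\dot q|=2k$. Put
\begin{gather*}
\mu=b^{2m}e^{-f},\qquad F=\dot f,\qquad \gamma=F+2m(1-y),\\
h=\dot y-y^2+1,\qquad H=q^2\mu h.
\end{gather*}
Then $\mu\dot q=wq'/q$, and the equation $R_0+f''=R_1+f'a'/a$ says that $2mH=w(af''-a'f')$. So Lemma \ref{ends} applies to $\mu\dot q$ and $H$. From \eqref{sol} and \eqref{lin} we obtain
\begin{gather}
\dot y=y^2-1+h,\qquad \dot F=2yF+2mh,\qquad \dot H=q^2\mu F(y^2-1),\label{e1}\\
\dot\mu=(2m-\gamma)\mu,\quad\ \dot\gamma=2y\gamma+2m(1-y)^2,\quad\ (\mu\dot q)^{\cdot}=-4n\mu(1-q),\label{e2}\\
(b^2)^{\cdot}=2yb^2,\qquad (\mu qy)^{\cdot}=\mu(2n-2q-\lambda b^2).\label{e3}
\end{gather}

\begin{lemma}\label{closing}
We have $q\leq1$, so $\mu\dot q$ is nonincreasing. If the left end is a tip, then $\dot q\leq0$. If it is a bolt, placed at $r=0$, then $q<1$, $\gamma(0)\leq4m$, and
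$$\dot q<2(1-q)\quad\text{wherever }\gamma>4m.$$
\end{lemma}

\begin{proof}
If $q>1$ at a point, orient the interval so that $\dot q\geq0$ there. Then $\mu\dot q$ is positive and increasing to the right, contradicting Lemma \ref{ends}. Thus $q\leq1$, and the claim about tips follows.

With a bolt, $q\not\equiv1$, so $q<1$ by uniqueness for the linear equation satisfied by $1-q$. The functions $E=\gamma-4m$ and $G=\mu(\dot q-2+2q)$ satisfy
$$\dot E=2yE+2m(1+y)^2,\qquad \dot G=2G+2\mu(1-q)E.$$
If $E>0$ and $G\geq0$ at some $r\geq0$, then $G$ is positive and increasing afterwards. Since $\mu\dot q\geq G$, this contradicts Lemma \ref{ends}. Finally $G(0)=2\mu(0)(k-1)\geq0$, so $E(0)\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Suppose that $f$ is constant. Then there is no infinite end, $h=0$, and $(y^2-1)/b^2$ is constant. If this constant is positive, orient the interval so that $y<-1$. Then $b$ is decreasing, so the left end is a bolt, and $\gamma(0)>4m$. This contradicts Lemma \ref{closing}. Hence $|y|\leq1$.

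By Lemma \ref{monof}, it remains to exclude the case $F>0$, $y\not\equiv\pm1$. Here the left end is a bolt or a tip. By uniqueness in \eqref{e1}, $h\neq0$ at any interior point with $y=\pm1$.

\smallskip
\emph{Step 1: $y<1$, and $y$ crosses $-1$.}
Suppose $y\geq1$ at an interior point. If $H\geq0$ there, then to the right $y>1$ and $H$ is positive and increasing. If $H<0$ there, then to the left $y>1$ and $H$ is negative and increasing in $r$. Both contradict Lemma \ref{ends}. So $y<1$.

Since $H$ tends to zero along sequences at both ends and $\dot H\not\equiv0$, we have $y<-1$ somewhere. At a left tip there are points with $y>0$ arbitrarily near the end. At a left bolt, \eqref{e1} gives $|h(r)|\leq Cr\max_{[0,r]}F$ for small $r$. Thus $h(0)=0$, and $F(0)>0$ by Gronwall's inequality. Then $\gamma(0)\leq4m$ gives $y(0)>-1$. In either case there is a point $r_*$ with $y(r_*)=-1$ and $h(r_*)<0$. In the case of a bolt we take the first point with $y=-1$.

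Put $\zeta=1-y>0$, so that $\gamma=F+2m\zeta$, and let $S=\gamma(1+y)/h$. Wherever $h\neq0$, equations \eqref{e1} and \eqref{e2} give
\begin{equation}\label{ric}
\dot S=\gamma(1-S)+2\Big(m+y+\frac{\dot q}q\Big)S+\frac{\zeta F}{\gamma}S(S-1).
\end{equation}

\emph{Step 2: $S$ is unbounded after $r_*$.}
Let $J=(r_*,r^*)$ be the maximal interval on which $h<0$. There $y<-1$, $S>0$ and $\dot F\leq-2F$, so $F$ is integrable on $J$. Also
$$(\log|H|)^{\cdot}=-\zeta FS/\gamma\geq-FS/(2m).$$
If $S$ were bounded, $H$ would stay away from zero up to $r^*$. This is impossible, whether $r^*$ is an interior point or an end.

\smallskip
\emph{Step 3: a differential inequality on $J$.}
Put $Z=nS/(2m)$. We claim that
\begin{equation}\label{Z}
\dot Z\leq2\frac{\dot q}qZ-\zeta(Z-1)\Big(n-\frac Z4\Big)\qquad\text{when }1\leq Z\leq8.
\end{equation}
Let $p=2m\zeta/\gamma\in(0,1)$. Since $\zeta>2$, we have $2(m+y)\leq(m-1)\zeta$. So \eqref{ric} gives
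$$\dot S-2\frac{\dot q}qS\leq-\zeta\Big[(S-1)\Big(\frac{2m}p-(1-p)S\Big)-(m-1)S\Big].$$
Now $S\geq1$ and $\frac{2m}p-(1-p)S\geq2m-(\sqrt S-\sqrt{2m})_+^2$. Therefore
$$\dot Z-2\frac{\dot q}qZ\leq-\zeta\big[n(Z-1)-(S-1)(\sqrt Z-\sqrt n)_+^2\big].$$
For $n\leq Z\leq8$ we have
$$(S-1)(\sqrt Z-\sqrt n)^2\leq\Big(2-\frac1m\Big)\big(1-\sqrt{n/8}\big)^2Z(Z-1).$$
The coefficient equals $1/4$ for $n=2$, is below $0.23$ for $n=3$, and is below $0.18$ for $4\leq n\leq8$. This proves \eqref{Z}.

If $\dot q(r_*)\leq0$, then $\dot q\leq0$ on $J$. Since $Z(r_*)=0$, inequality \eqref{Z} keeps $Z$ below $2$, contradicting Step 2. So the left end is a bolt, and $\dot q>0$ on $[0,r_*]$.

\smallskip
\emph{Step 4: $q_*=q(r_*)$ is greater than $4/(7n+2)$.}
On $(0,r_*)$ we have $|y|<1$ and $h<0$, and $\rho=-1/S$ goes from $0$ to $\infty$. Since $\zeta F\leq\gamma^2/(8m)$, equation \eqref{ric} gives $\dot\rho\leq\gamma(\rho+1)(\rho+\frac1{8m})$. With $\theta(r)=\int_0^r\gamma$, it follows that
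$$\theta_*:=\theta(r_*)\geq\frac{8m}{8m-1}\log(8m)>\theta_0,$$
where $\theta_0=2.37$ for $m=1$, $\theta_0=2.95$ for $m=2$, and $\theta_0=3.3$ for $m\geq3$.

By \eqref{e2}, $\dot\gamma\leq(1+y)\gamma\leq2\gamma$. Hence $\gamma\leq4m+2\theta$, and for $r\leq r'\leq r_*$,
$$\frac{\mu(r')}{\mu(r)}=e^{2m(r'-r)}e^{\theta(r)-\theta(r')}\geq\frac{\gamma(r')}{\gamma(r)}e^{\theta(r)-\theta(r')}.$$
Integrating the last equation of \eqref{e2} from $r$ to $r_*$, we get
$$\dot q\geq4n(1-q_*)(1-e^{\theta-\theta_*})/\gamma.$$
We integrate once more and use Chebyshev's inequality for two decreasing functions:
$$\frac{q_*}{1-q_*}\geq n\int_0^{\theta_0}\frac{1-e^{\theta-\theta_0}}{(2m+\theta)^2}\,d\theta\geq\frac{(m+1)(\theta_0-1+e^{-\theta_0})}{2m(2m+\theta_0)}>\frac4{7m+5}.$$
The last inequality follows from $1.46/4.37>1/3$ for $m=1$, from $6/27.8>4/19$ for $m=2$, and from $2.3(m+1)(7m+5)>8m(2m+3.3)$ for $m\geq3$. This proves the claim.

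\smallskip
\emph{Step 5: a barrier on $J$.}
Let $z=\frac{7n+2}4\max_{[0,r]}q$. Then $1<z<\frac{7n+2}4$ on $J$. Since $\dot q$ changes sign at most once, $z$ is $C^1$. Since $\gamma>4m$ on $J$, Lemma \ref{closing} gives
$$\frac{\dot z}z=\Big(\frac{\dot q}q\Big)_+\leq2u,\qquad u:=\frac{7n+2}{4z}-1.$$
We claim that $Z<\Phi:=\min\{(7z-4)/3,\,8\}$ on $J$. At a first point of equality, $1<Z\leq8$, and $Z<8$ if $n=2$. So $D=(Z-1)(n-Z/4)$ is positive, and \eqref{Z} gives $\dot Z<2Z\dot z/z-2D$.

If $z\geq4$ at this point, then $Z=8$ and $u\leq7(n-2)/16$, so $\dot Z<32u-14(n-2)\leq0$. If $z<4$, we use $7z-8\leq4z(z-1)$ and $uz\leq\frac74(n-Z/4)$ to get
$$(Z-\Phi)^{\cdot}<\frac{\dot z}z\cdot\frac{7z-8}3-2D\leq\frac83uz(z-1)-2D\leq0.$$
Neither is possible at a first point of equality. Thus $Z<8$ on $J$, contradicting Step 2.
\end{proof}

\begin{corollary}\label{list}
Up to scaling, an admissible soliton without tips is one of the following.
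\begin{enumerate}
\item With no bolt, it is the cylinder.
\item With one bolt, $k<n$ and it is the FIK soliton. On it $b$ is unbounded and $f'$ is a positive multiple of $a$.
\item With two bolts, $k<n$ and it is the Koiso-Cao soliton or the Einstein metric of Page and B\'erard-Bergery.
\end{enumerate}
\end{corollary}

\begin{proof}
The first case follows from Lemmas \ref{ends} and \ref{monof}. The named metrics are known to exist for $k<n$, so it suffices to prove uniqueness and that $k<n$. By \eqref{e3},
\begin{equation}\label{bolt}
\lambda b^2=2n-2ky\ \text{ at a left bolt},\qquad \lambda b^2=2n+2ky\ \text{ at a right bolt}.
\end{equation}

In the K\"ahler case take $y\equiv1$ and use $\beta=b^2$ as the variable. By \eqref{e1}, $f=\nu\beta+$const for a constant $\nu$. At an infinite end, $\beta\to\infty$ and $\nu>0$. So $\lambda\beta$ runs from $2(n-k)>0$ to $2(n+k)$ or $\infty$. Equation \eqref{e3} reads
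$$\frac d{d\beta}\big(2\beta^ne^{-\nu\beta}q\big)=(2n-\lambda\beta)\beta^me^{-\nu\beta}.$$
The integral of the right side must vanish. After multiplication by $e^{2n\nu/\lambda}$ this integral is strictly increasing in $\nu$. So $\nu$ and $q$ are determined.

Otherwise $f$ is constant and $|y|<1$. After translating $r$, we have $y=-\tanh r$ and $b^2=C\cosh^{-2}r$ on an interval $[r_-,r_+]$. By \eqref{bolt}, the function $n\cosh2r-k\sinh2r$ takes the same value at $r_+$ and $-r_-$. Hence
\begin{equation}\label{alt}
r_+=-r_-\qquad\text{or}\qquad\tanh(r_+-r_-)=k/n.
\end{equation}
The function $\Lambda=\dot q/(2-2q)$ goes from $k$ to $-k$ and satisfies
$$\dot\Lambda=2m\Lambda\tanh r+2\Lambda^2-2n.$$
It has exactly one zero, where $\dot\Lambda<0$. At a critical point, $\ddot\Lambda$ would have the sign of $\Lambda$. Considering the critical points nearest to the zero, we see that $\dot\Lambda<0$ everywhere.

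For $0<\kappa\leq k$, let $l(\kappa)$ be the length of $[r_1,r_2]=\{|\Lambda|\leq\kappa\}$. Since $\tanh r_2-\tanh r_1<2\tanh l$,
$$\frac{dl}{d\kappa}\geq\frac4{|\dot\Lambda(r_1)|+|\dot\Lambda(r_2)|}>\frac1{n-\kappa^2+m\kappa\tanh l}.$$
The function $\operatorname{artanh}(\kappa/n)$ solves the corresponding equation. By comparison, $k<n$ and $\tanh l(k)>k/n$. So $r_+=-r_-$ in \eqref{alt}. The Dirichlet problem \eqref{e2} for $q$ has a unique solution, which is therefore even. Thus $\Lambda(0)=0$, and this determines $\Lambda$, $r_\pm$ and $q$.
\end{proof}

\section{\bf Curvature estimates}

From now on $g(t)$ is a maximal solution of \eqref{rf} of the form \eqref{ansatz}. We write $\tau=T-t$ and $\Box=\partial_t-\Delta$, with time derivatives taken at fixed $x$. Positive constants $c,C$ may depend on the solution. We have
\begin{equation}\label{flow}
\Box\log a=-\frac{2mq}{b^2},\qquad\Box\log b=\frac{2q-2n}{b^2},\qquad\Box\log q=\frac{4n(1-q)}{b^2}.
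\end{equation}
The functions $A=a_s$ and $B=b_s$ satisfy
\begin{align}
A_t&=A_{ss}+\Big(\frac{2mB}b-\frac Aa\Big)A_s-\frac{2m}{b^2}\big(AB^2+3qA-4q^{3/2}B\big),\label{A}\\
B_t&=B_{ss}+\Big(\frac Aa+\frac{(2m-2)B}b\Big)B_s\label{B}\\
&\qquad+\frac1{b^2}\Big[\big(2n-6q-(2m-1)B^2\big)B-\frac{A^2B}q+4\sqrt q\,A\Big].\notag
\end{align}

\begin{lemma}\label{basic}
We have $T<\infty$, $\ b+q+|a_s|+|b_s|\leq C$ and $\tau\leq C\max_Xb^2$. Moreover $\frac d{dt}\min_X b^2\geq-4n$, and the condition $q\leq1$ is preserved.
\end{lemma}

\begin{proof}
By \eqref{flow} and the maximum principle, $q\leq\max\{1,\max q(\cdot,0)\}$, the bound for $\min b^2$ holds, and $\max_X\max\{a^2,b^2\}$ decreases at rate at least $4m$. This proves everything except the gradient bounds. For $B>0$, the last two terms in the bracket of \eqref{B} add up to at most $4q^2/B$. Since $B=0$ on the sections, $B\leq C$, and by symmetry $|B|\leq C$. Then \eqref{A} bounds $|A|$, which equals $k$ on the sections.
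\end{proof}

Let $\cA=\frac{2\pi}k\int a\,ds$ be the area of a fiber. Integration by parts gives
$$\frac{d\cA}{dt}=-8\pi+\frac{4\pi m}k\int\frac{b_s^2-q}{b^2}\,a\,ds.$$
So there is $\epsilon_0>0$, depending only on $n$ and $\sup|b_s^2-q|$, with the following property. If
\begin{equation}\label{thin}
\cA<\epsilon_0\min_X b^2
\end{equation}
at one time, then from that time on $-12\pi\leq d\cA/dt\leq-4\pi$ and $\epsilon_0\min b^2-\cA$ is increasing. In particular $b\geq c$.

The next proof follows the blow-up arguments of \cite{Fo, Ap}.

\begin{proposition}\label{dich}
Exactly one of the following holds.
\begin{enumerate}
\item[(i)] $|Rm|\leq Cb^{-2}$ on $X\times[0,T)$.
\item[(ii)] Inequality \eqref{thin} holds at some time, the flow is of Type I, and case (2) of Theorem \ref{main} occurs.
\end{enumerate}
\end{proposition}

\begin{proof}
Since the curvature is unbounded, \eqref{thin} excludes (i). Suppose that (i) fails. Take any sequence $(p_j,t_j)$ at which $b^2|Rm|$ attains its maximum over $X\times[0,t_j]$ and tends to infinity. Rescale parabolically so that $|Rm|=1$ at this point, and put $\phi_j=\log(b/b(p_j,t_j))$. In the rescaled flows,
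$$|Rm|\leq e^{-2\phi_j},\qquad|\partial_te^{2\phi_j}|\leq C,\qquad|\nabla\phi_j|^2+|\Box\phi_j|\leq o(1)e^{-2\phi_j}.$$
Thus $\phi_j\to0$ on bounded sets at the final time. If this holds at some time, then $\phi_j$ is locally bounded on a preceding time interval of fixed length. Its limits there have zero gradient and solve the heat equation weakly, so they vanish. By induction, $\phi_j\to0$ on bounded subsets of space-time.

By Perelman's noncollapsing theorem \cite{P}, a subsequence converges to a non-flat, noncollapsed ancient solution with bounded curvature. By \eqref{oneill}, its universal cover is the product of $\CC^m$ and a surface tangent to the fibers. The surface is a two-dimensional $\kappa$-solution, hence a round sphere \cite[11.3]{P}. By the Bonnet-Myers theorem, the whole rescaled fiber converges to this sphere. Therefore
$$\cA(t_j)\,|Rm|(p_j,t_j)\leq C,\qquad \cA(t_j)/\min b^2(\cdot,t_j)\to0.$$
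So \eqref{thin} holds, $c\leq b\leq C$, and both $\cA$ and the volume are comparable to $\tau$. As the sequence was arbitrary, $\tau|Rm|\leq C$ at all running maxima of $b^2|Rm|$, and hence everywhere.

The same splitting argument applies to the rescalings $g_j$. By the Gauss-Bonnet theorem, each fiber has a point of curvature at least $c/\tau$, so the whole fibers again converge to round spheres. The rescaled base converges to $\CC^m$. Thus every limit is the shrinking $\CC^m\times\CC\PP^1$ with singular time $0$.
\end{proof}

Until the end of section 6 we assume (i). Then
\begin{equation}\label{bt}
|\partial_tb^2|\leq C,
\end{equation}
so $b$ extends continuously to $t=T$. For $t\geq T/2$, each point has a two-sided parabolic neighborhood of size $cb$, cut off at time $T$, on which $b$ varies by a factor of at most $2$. On it, Shi's estimates give $|\nabla^iRm|\leq C_ib^{-2-i}$. By noncollapsing,
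\begin{equation}\label{nc}
Vol\,B(p,\rho)\geq c\rho^{2n}\qquad\text{for }\rho\leq c\,b(p).
\end{equation}
Take $\rho=c\min\{b,d\}$. Since $a>0$ and $|a_{ss}|\leq Ca/b^2$ on $B(p,2\rho)$, Riccati comparison gives $|a_s|\leq Ca/\rho$ on $B(p,\rho)$. So this ball has volume at most $Ca(p)\rho^{2n-1}$, and
\begin{equation}\label{alow}
a\geq c\min\{b,d\}.
\end{equation}

We measure the separation from the sections by volume. Define $\sigma_0,\sigma_\infty$ and $\sigma$ by
$$\sigma_0(x)^{2n}=Vol\{x'\leq x\},\quad\sigma_\infty(x)^{2n}=Vol\{x'\geq x\},\quad\sigma=\min\{\sigma_0,\sigma_\infty\}.$$
Since $R\geq-C$, the functions $e^{-Ct}\sigma_0$ and $e^{-Ct}\sigma_\infty$ are nonincreasing in $t$. Lemma \ref{basic} gives $\sigma\leq C(b+d)$. Applying \eqref{nc} at a maximal $c\rho$-separated set of levels, we get for all $\rho>0$
\begin{equation}\label{pack}
\operatorname{length}\{x'\leq x:\ b(x')\geq\rho\}\leq C\rho+C\sigma_0(x)^{2n}\rho^{1-2n}.
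\end{equation}

The next lemma applies the maximum principle on local limits, a method used in \cite{Ap}.

\begin{lemma}\label{neck}
There is $L$ such that $|y|\leq\frac12$, $d\geq b$ and $\partial_tb^2\leq-2m$ wherever $\sigma\geq Lb$.
\end{lemma}

\begin{proof}
Call $(x_j,t_j)$ a neck sequence if $\sigma/b\to\infty$. Then $b\to0$ and $d/b\to\infty$. Rescale so that $b(x_j,t_j)=1$. By \eqref{alow} and Shi's estimates, $a$ and $b$ subconverge smoothly to a positive solution on a backward parabolic neighborhood of fixed size. By the monotonicity of $\sigma_0$ and $\sigma_\infty$, every point of such a local limit is itself the limit of a neck sequence.

Let $\Psi$ be one of $\pm q$, $\pm b_s$, $bb_{ss}$. The supremum of its limits along neck sequences is finite, and is attained by a diagonal argument. For any sequence attaining it, $\Psi$ has a maximum at the center of the local limit, where $\Psi_s=0$ and $\Psi_t\geq0\geq\Psi_{ss}$.

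Applying this to $\pm q$ and using \eqref{flow}, we get $a\equiv b$ on all local limits. Then \eqref{B} becomes
$$B_t=B_{ss}+(2m-1)\frac BbB_s+\frac{2m}{b^2}B(1-B^2),$$
so $|B|\leq1$. For $U=bb_{ss}$ one computes (compare \cite{AK})
$$U_t=U_{ss}+(2m-3)\frac BbU_s-\frac{2U^2+4(2m-1)B^2U+4mB^2(1-B^2)}{b^2}.$$
Hence $U\leq0$ on all local limits, and $U<0$ where $0<|B|<1$.

Suppose that $B\to2\delta>0$ along a neck sequence. Let $x_j'<x_j$ be the nearest point with $B=\delta$. The region between them has volume $O(b(x_j)^{2n})$, and $b(x_j')\leq b(x_j)$. So $(x_j',t_j)$ is a neck sequence. Along it $U\geq0$ and $B=\delta\in(0,1)$, which is a contradiction. By symmetry, $B\equiv0$ on all local limits. They are therefore pieces of the shrinking cylinder, on which $y=0$ and $\partial_tb^2=-4m$.
\end{proof}

\begin{lemma}\label{between}
If $x_-\leq x\leq x_+$, then $b(x)\geq c\min\{b(x_-),b(x_+),\sqrt\tau\}$.
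\end{lemma}

\begin{proof}
Let $\rho=b(x,t)$ and suppose $b(x_\pm,t)\geq K\rho$, with $K$ large. By \eqref{bt}, $b(x_\pm)\geq K\rho/2$ during $[t,t+\rho^2]\cap[t,T)$. While $\min_{[x_-,x_+]}b\leq2\rho$, estimate \eqref{nc} at $x_\pm$ shows that a minimum point has $\sigma\geq cK\rho\geq Lb$. So the minimum of $b^2$ decreases at rate at least $2m$. Hence $\tau\leq\rho^2/(2m)$.
\end{proof}

We will produce solitons by Perelman's entropy argument, in a form that needs no global Type I bound.

\begin{lemma}\label{limit}
Let $x(t)$ be a path, defined for $t$ near $T$, with speed at most $C/\sqrt\tau$ and with $b(x(t),t)$ comparable to $\sqrt\tau$. Let $t_j\to T$. Take a subsequential limit of the uniformly Lipschitz functions $a,b$ of $g(t_j)/(T-t_j)$, with arclength measured from $x(t_j)$. On the component of $\{b>0\}$ containing the base point, the convergence is smooth and
$$Ric+\nabla^2f=\tfrac12g,\qquad R\geq0,$$
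for a radial function $f$ that is bounded below.
\end{lemma}

\begin{proof}
Smooth convergence follows from \eqref{alow} and Shi's estimates, and $R\geq0$ follows from $R\geq-C$ before rescaling.

For $t_i\to T$, let $u_i$ solve the conjugate heat equation on $[0,t_i]$. As final datum take the square of a radial bump function of width $c\sqrt{T-t_i}$ at $x(t_i)$, normalized to have mass one. Perelman's entropy $\mathcal{W}(g(t),u_i,\tau)$ is at most $C$ at $t=t_i$, and so at all earlier times.

The conjugate heat kernel based at time $t_i$ is at most $C(t_i-t)^{-n}$ \cite[Theorem 7.1]{Ba}. It is at least $(4\pi(t_i-t))^{-n}e^{-l}$, where $l$ is the reduced distance \cite[9.5]{P}. Following the path $x(\cdot)$ shows that $l\leq C$ from any point of the support of $u_i(t_i)$ to $(x(t),t)$, once $t_i$ is close to $T$. So a subsequence of the $u_i$ converges to a radial solution $u=(4\pi\tau)^{-n}e^{-f}$ with
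$$f\geq-C,\qquad f(x(t),t)\leq C,\qquad\mathcal{W}\leq C.$$
By the entropy formula \cite[3.4]{P},
$$\int_{T/2}^T\int_X\tau\Big|Ric+\nabla^2f-\frac g{2\tau}\Big|^2u\,dV\,dt<\infty.$$
Near any compact connected part of the component, the rescaled flows and the functions $e^{-f}$ subconverge smoothly on a short two-sided time interval. The limit of $e^{-f}$ is positive by the strong maximum principle. The convergence of the integral now gives the soliton equation.
\end{proof}

\section{\bf Type I singularities}

Put
$$\psi=bb_s-a=a(y-1),\qquad V=\frac{a_s}a+(2m-2)\frac{b_s}b-\frac{2a}{b^2},$$
and let $b_0(t)$ and $y_0(t)$ be the values of $b$ and $y$ on $D_0$. The following formula holds for every solution of the form \eqref{ansatz}, without assumption (i).

\begin{proposition}\label{mono}
Let $\Omega(x)\geq0$ be smooth and constant near each end, with $\Omega(0)=1$. Then for almost every $t$,
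\begin{equation}\label{mon}
\frac d{dt}\Big(b_0^2+2\int\Omega\psi_+\,ds\Big)\leq-4(n-k)+2\int(\Omega_{ss}-V\Omega_s)\psi_+\,ds.
\end{equation}
Moreover, the condition $|y|\leq1$ is preserved.
\end{proposition}

\begin{proof}
We have $\psi\,ds=d(b^2/2)-a\,ds$, $\ \partial_t(b^2/2)=-b^2R_2$ and
$$\partial_t(a\,ds)=\Big[\Big(2a_s+\frac{2mab_s}b\Big)_s+\frac{2ma(b_s^2-q)}{b^2}\Big]ds.$$
Combining these gives
\begin{equation}\label{cons}
\partial_t(\psi\,ds)=\Big[(\psi_s+V\psi)_s-\frac{2mq(y+1)}{b^2}\psi\Big]ds.
\end{equation}
The flux $\psi_s+V\psi=ay_s+(a_s+aV)(y-1)$ is smooth up to the ends. It equals $2k(y-1)$ on $D_0$ and $-2k(y-1)$ on $D_\infty$.

Multiply \eqref{cons} by $\Omega\chi_\delta(y-1)$, where $\chi_\delta$ increases from $0$ to $1$ on $[0,\delta]$ and $\chi_\delta'\leq2/\delta$. The last term of \eqref{cons} gives a nonpositive contribution. After integration by parts, so does the boundary term on $D_\infty$. The term containing $\chi_\delta'$ is at most $C\int_{\{0<y-1<\delta\}}|y_s|\,ds$, which tends to zero with $\delta$. So the locally Lipschitz function $\int\Omega\psi_+ds$ satisfies
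$$\frac d{dt}\int\Omega\psi_+\,ds\leq-2k(y_0-1)_++\int(\Omega_{ss}-V\Omega_s)\psi_+\,ds.$$
Taking $\Omega\equiv1$ shows that $y\leq1$ is preserved, and by symmetry so is $y\geq-1$. Finally, evaluating $R_2$ on $D_0$ gives $\frac d{dt}b_0^2=-4(n-k)+4k(y_0-1)$, and \eqref{mon} follows.
\end{proof}

In the rest of this section $k<n$ and $t\geq T/2$. We first show that a section cannot cap off a long thin neck.

\begin{lemma}\label{cap}
There is $\epsilon>0$ such that, for every $0<P\leq\sqrt\tau$, some point has $\sigma_0\leq P$ and $b\geq\epsilon P$. The same holds for $\sigma_\infty$.
\end{lemma}

\begin{proof}
We will fix a large $K$, and then take $\epsilon<1/(LK)$ small. Suppose that $b<\rho:=\epsilon P$ on $\{\sigma_0\leq P\}$ at time $t$. It suffices to show $\tau\leq CK^2\rho^2$ with $C$ independent of $\epsilon$, since this is false for small $\epsilon$.

If $b<K\rho$ everywhere, this follows from Lemma \ref{basic}. Otherwise let $x'$ be the first point with $b=K\rho$. Then $\sigma_0(x')>P>LK\rho$. If $\sigma_\infty(x')\leq LK\rho$, then \eqref{nc} gives $b\leq CK\rho$ everywhere, and Lemma \ref{basic} applies again.

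So assume $\sigma(x')\geq Lb(x')$. By Lemma \ref{neck}, \eqref{alow} and Shi's estimates, $y<1$ near $x'$ during $[t,t+cK^2\rho^2]\cap[t,T)$. Let $\Omega$ fall from $1$ to $0$ just to the left of $x'$. By \eqref{mon}, the positive quantity $b_0^2+2\int\Omega\psi_+ds$ decreases at rate at least $4(n-k)$ during this time.

We estimate it at time $t$. If $x\leq x'$ and $\psi(x)>0$, then $\sigma<Lb$ at $x$ by Lemma \ref{neck}. Since $\sigma_\infty(x)\geq LK\rho\geq Lb(x)$, we get $\sigma_0<Lb<P$, and so $b<\rho$. By \eqref{pack}, the set of such $x$ with $2^{-i-1}\rho\leq b<2^{-i}\rho$ has length at most $C2^{-i}\rho$. As $\psi\leq Cb$, summing over $i$ gives
$$b_0^2+2\int\Omega\psi_+\,ds\leq C_1\rho^2,$$
with $C_1$ independent of $K$ and $\epsilon$. Choose $K$ with $4(n-k)cK^2>C_1$. Then $\tau\leq cK^2\rho^2$.
\end{proof}

\begin{corollary}\label{cone}
We have $b\geq c\min\{d,\sqrt\tau\}$. For each $C_0$ there is $C$ such that any point with $\sigma_0\leq C_0\sqrt\tau$ and $b\geq\sqrt\tau/C_0$ has $s\leq C\sqrt\tau$.
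\end{corollary}

\begin{proof}
Applying \eqref{pack} to dyadic ranges of $\sigma_0$, we see that
\begin{equation}\label{star}
b\geq c\sigma_0\ \text{ on }[0,x]\quad\Longrightarrow\quad s(x)\leq C\sigma_0(x).
\end{equation}
Lemma \ref{cap} for both sections, with $P=\min\{\sigma,\sqrt\tau\}$, and Lemma \ref{between} give $b\geq c\min\{\sigma,\sqrt\tau\}$. If $\sigma(x)\leq\sqrt\tau$, say with $\sigma(x)=\sigma_0(x)$, then \eqref{star} gives $d\leq C\sigma\leq Cb$. This proves the first claim.

Let $x$ be as in the second claim and let $x'\leq x$. Apply Lemma \ref{cap} with $P=\min\{\sigma_0(x'),\sqrt\tau\}$, and Lemma \ref{between} with $x_+=x$. This gives $b(x')\geq c\sigma_0(x')$, so \eqref{star} applies.
\end{proof}

\begin{theorem}\label{type1}
If $k<n$, then $b^2\geq c\tau$. In particular the flow is of Type I.
\end{theorem}

\begin{proof}
By Corollary \ref{cone} and $|b_s|\leq C$, it suffices to prove the bound on the sections. Suppose that $b_0(t_j)^2/\tau_j\to0$, where $\tau_j=T-t_j\to0$. Then $b_0^2\leq C\tau$ by \eqref{bt}.

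We first construct a path for Lemma \ref{limit}. Define times $t^i$ by $T-t^i=(1-\alpha)^iT/2$, with $\alpha>0$ small. Let $x^i$ be the point given by Lemma \ref{cap} at time $t^i$ with $P=\sqrt{T-t^i}$. During $[t^i,t^{i+2}]$ it satisfies $b\geq\epsilon\sqrt\tau/2$ and $\sigma_0\leq C\sqrt\tau$, and hence $s\leq C\sqrt\tau$. During $[t^{i+1},t^{i+2}]$, move from $x^i$ to $x^{i+1}$ at constant $g(t^{i+1})$-speed. By Lemma \ref{between}, $b$ is comparable to $\sqrt\tau$ between these points. So the path has the required properties, and it stays in $\{s\leq C\sqrt\tau\}$.

Consider a limit of $g(t_j)/\tau_j$, with arclength measured from $D_0$. It is defined on an interval of length $s_+\in(0,\infty]$. It has $b(0)=0$ and $b\geq c\min\{d,1\}$. By Lemma \ref{limit} it is a soliton on all of $(0,s_+)$. By (i), Lemma \ref{basic} and \eqref{alow}, the left end is a tip, and the right end is a bolt, a tip or infinite. Theorem \ref{rigid} gives $y\leq1$ on the limit.

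Let $3s_1=\min\{s_+,1\}$. Choose $\Omega_j(x)$ so that, at time $t_j$, it is a fixed function of $s/\sqrt{\tau_j}$ falling from $1$ to $0$ on $[s_1,2s_1]$. Since $\psi_+\leq Cb$, dominated convergence gives
$$b_0^2+2\int\Omega_j\psi_+\,ds=o(\tau_j)\qquad\text{at time }t_j.$$
On the transition region of $\Omega_j$, the rescaled flows have uniformly bounded geometry for a definite time. So for small $\delta$ and $t\in[t_j,t_j+\delta\tau_j]$, we have there
$$\psi_+\leq(o(1)+C\delta)\sqrt{\tau_j},\qquad|(\Omega_j)_{ss}-V(\Omega_j)_s|\leq C/\tau_j,$$
and the region has length at most $C\sqrt{\tau_j}$. For $\delta$ small and $j$ large, the right side of \eqref{mon} is at most $-2(n-k)$ on this time interval. Then a positive quantity is at most $o(\tau_j)-2(n-k)\delta\tau_j$ at the end of the interval, which is a contradiction.
\end{proof}

\section{\bf Blow-up limits}

We continue to assume (i), and $k$ is again arbitrary.

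\begin{proposition}\label{blow}
If $b^2\geq c\tau$, then case (1) or case (3) of Theorem \ref{main} holds. If in addition $b(\cdot,T)$ vanishes on a section, then $k<n$.
\end{proposition}

\begin{proof}
If $b(p,T)>0$, then $p$ is regular and the limit at $p$ is flat $\CC^n$. If $b(p,T)=0$, then $b(p,t)^2$ is comparable to $\tau$ by \eqref{bt}. The flows $(X,g_j,p)$ subconverge to a complete flow with bounded curvature at each time. By Lemma \ref{limit} for the constant path, its slice at any time $t'<0$ is an admissible soliton without tips, with $\lambda=1/(2|t'|)$. So the limit is the self-similar flow of a soliton in Corollary \ref{list}. In particular $p$ is singular.

Let $p$ be a singular point on a section. Then the limit has a bolt, so $k<n$, and there are three possible limits. The set of subsequential limits of the continuous family $(X,g(t)/\tau,p)$ is connected. Hence the limit does not depend on the sequence. If it is compact, then case (3) holds.

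Otherwise each section is regular or has the FIK soliton as its limit. In either event $b^2/\tau$ is unbounded, so \eqref{bt} provides a regular point. Thus the volume is bounded away from zero.

It remains to consider a singular point $p\notin D_0\cup D_\infty$. We claim that $s(p)/\sqrt\tau\to\infty$. If $D_0$ is regular, this follows from $|b_s|\leq C$. If $D_0$ is singular, we use
$$\frac d{dt}\log\frac{s(p)}{\sqrt\tau}=\frac1{s(p)}\int_0^{s(p)}\Big(\frac1{2\tau}-R_0\Big)ds.$$
On the FIK soliton with $\tau=1$, the right side equals $f'(s)/s$, which is positive on $[0,\infty)$ by Corollary \ref{list}. So for every $P$ and all $t$ close to $T$, the left side is at least $c_P/\tau$ whenever $s(p)\leq P\sqrt\tau$. This proves the claim. The same holds for the distance to $D_\infty$. Hence every limit at $p$ has no bolt and is the cylinder.
\end{proof}

Proposition \ref{dich}, Theorem \ref{type1} and Proposition \ref{blow} prove Theorem \ref{main}, except for its last sentence.

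Now let $k\geq n$. In case (ii) of Proposition \ref{dich}, the flow is of Type I and the sections do not shrink. Consider case (i). If $b(\cdot,T)>0$ on both sections, then Lemma \ref{between} gives $b^2\geq c\tau$. So the flow is of Type I, and case (1) holds.

Conversely, suppose that the flow is of Type I. At a minimum point of $b$ we have $|Rm|\geq cb^{-2}$. Indeed, a section is totally geodesic with Ricci curvature $2n/b^2$. At an interior minimum, $q/b^2$ is a sectional curvature and $R_2+b_{ss}/b=(2n-2q)/b^2$. Hence $b^2\geq c\tau$, and Proposition \ref{blow} shows that neither section shrinks. This proves Theorem \ref{main2}, except for the existence statement.

\section{\bf Neckpinches and Type II singularities}

Let $\mathcal{C}$ be the class of metrics \eqref{ansatz} with $q\leq1$ and $|y|\leq1$. It is preserved by the flow, by Lemma \ref{basic} and Proposition \ref{mono}. In this class $|b_s|\leq1$, so the constant $\epsilon_0$ in \eqref{thin} depends only on $n$. Thus case (ii) of Proposition \ref{dich} is an open condition on $g_0\in\mathcal{C}$.

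\begin{lemma}\label{pinch}
There is $\delta=\delta(n)>0$ with the following property. Suppose that $g(t_0)\in\mathcal{C}$ has $|Rm|\leq P^{-2}$ and injectivity radius at least $P$ on $\{d\leq P\}$. Suppose also that $b(x_0,t_0)\leq\delta P$ at a point with $d\geq P$. Then both sections are regular at time $T$.
\end{lemma}

\begin{proof}
By pseudolocality (\cite[10.3]{P}, \cite{Lu}), $|Rm|\leq CP^{-2}$ within distance $cP$ of the sections during $[t_0,t_0+cP^2]\cap[t_0,T)$, with $c$ and $C$ depending only on $n$. Put $\rho=b(x_0,t_0)$. It suffices to show $T\leq t_0+3\rho^2$.

Let $v$ solve the heat equation with $v=s-s(x_0)$ at time $t_0$. Then $|\nabla v|\leq1$, so $\Box v^2\geq-2$. Also $\Box b^2\leq-4m$, and $b\leq\rho+|v|$ at time $t_0$. The maximum principle gives
$$b^2\leq3\rho^2+\tfrac32v^2-(t-t_0).$$
On the sections, the gradient bound and the local curvature bound give $|v(t)-v(t_0)|\leq C\sqrt{t-t_0}$. For small $\delta$, the function $v$ therefore keeps opposite signs on $D_0$ and $D_\infty$ up to time $t_0+3\rho^2$. If the flow existed at that time, we would have $b^2\leq0$ at a zero of $v$.
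\end{proof}

Choose a metric in $\mathcal{C}$ as follows. On fixed collars of the two sections, $b=1$ and $a$ rises from $0$ to $1$. Between the collars, $a=b$, $|b_s|\leq1$ and $\min b$ is very small. By Lemma \ref{pinch}, the sections are regular for the resulting flow. In case (ii) every point is singular, so case (i) holds. By section 6, the flow is of Type I and its non-flat limits are cylinders.

For $k<n$, the Einstein metric is its own blow-up limit. For a K\"ahler solution, $b^2$ decreases at rate $4(n-k)$ on $D_0$ and $4(n+k)$ on $D_\infty$. The flow exists until the first value, or the difference of the two values, vanishes \cite{TZ}. We can arrange either of these to vanish first, or both to vanish together. This gives the FIK soliton, $\CC^{n-1}\times\CC\PP^1$ and the Koiso-Cao soliton, and completes the proof of Theorem \ref{main}.

Finally let $k\geq n$. In the neckpinch metric above, replace $b^2$ by $b^2+\vartheta$, with $\vartheta\geq0$. This leaves $y$ and $\cA$ unchanged and decreases $q$, so it defines a path in $\mathcal{C}$. Case (ii) holds for large $\vartheta$ by \eqref{thin}, and fails for $\vartheta=0$. Let $\vartheta_*$ be the infimum of the open set of parameters for which it holds. Then the flow with parameter $\vartheta_*$ is in case (i).

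Suppose that this flow has $b(\cdot,T)>0$ on both sections. Its geometry is then bounded near them, while $\min b\to0$. So it satisfies the hypotheses of Lemma \ref{pinch}, with strict inequalities, at some time $t_0$ close to $T$. The flows with nearby parameters satisfy them too, so none of these is in case (ii). This contradicts the definition of $\vartheta_*$. Hence the volume of a section tends to zero, and the singularity is of Type II by section 6. This completes the proofs of Theorems \ref{main2} and \ref{general}.

\end{document}
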